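# Classification of $q$-Gaussian factors with many generators

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $0<|q|<1$. For all sufficiently large $n$, we prove that the $q$-Gaussian factor $\Gamma_q(\mathbb R^n)$ is not a free group factor, is not isomorphic to $\Gamma_q(\mathbb R^m)$ for $m\ne n$, and has trivial fundamental group. More generally, for $q$ in a compact subset of $(-1,1)\setminus\{0\}$ and $n$ large, the amplification $\Gamma_q(\mathbb R^n)^t$ determines $q$, $n$ and $t$.

## 1. Introduction

The formula $L(\mathbb F_r)^t\cong L(\mathbb F_{1+t^{-2}(r-1)})$ of Dykema and Rădulescu [D1, Ra] trades rescaling for free generators. Dykema's calculus of free scaled products [D2] develops this trade, and leaves open whether the number of generators and the scale are invariants. For free group factors they are not: OpenAI has announced that these factors are all isomorphic ([OA]; see also [Sh]).

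The free group factors are the case $q=0$ of the $q$-Gaussian algebras $\Gamma_q(H)$ of Bożejko and Speicher [BS, BKS]. Here $-1<q<1$ and $H$ is a separable real Hilbert space. These algebras are II$_1$ factors when $\dim H\ge2$ [Ri]. The best previous results on their isomorphism problem are the following.

* Guionnet and Shlyakhtenko [GS] proved that $\Gamma_q(\mathbb R^n)\cong L(\mathbb F_n)$ when $|q|$ is sufficiently small in terms of $n$.
* Caspers [Ca], building on [BCKW], proved that $\Gamma_q(\ell^2)\not\cong L(\mathbb F_\infty)$ for $q\ne0$.
* Ding and Yang [DY] proved that the factors $\Gamma_q(\ell^2)$ are pairwise non-isomorphic.

For finitely many generators the problem has remained open outside the range of [GS]; see the introduction of [AJW]. To my knowledge, no two factors $\Gamma_q(\mathbb R^n)$ and $\Gamma_p(\mathbb R^m)$ with $2\le m,n<\infty$ had been distinguished.

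**Theorem.** *For every $0<\kappa<1/2$ there is $n_0$ with the following property. Suppose that*
$$\kappa\le|q|\le1-\kappa,\qquad |p|\le1-\kappa,\qquad \dim H\ge n_0,\qquad \dim K\ge2,\qquad t>0 .$$
*Then $\Gamma_q(H)\cong\Gamma_p(K)^t$ if and only if $p=q$, $\dim K=\dim H$ and $t=1$.*

Taking $p=0$ and $p=q$ gives the following.

**Corollary.** *Let $0<|q|<1$. For all sufficiently large $n$:*

1. *$\Gamma_q(\mathbb R^n)$ is not isomorphic to any $L(\mathbb F_r)$, $1<r\le\infty$.*
2. *$\Gamma_q(\mathbb R^n)$ is not stably isomorphic to $\Gamma_q(\mathbb R^m)$ for any $m\ne n$.*
3. *$\Gamma_q(\mathbb R^n)$ has trivial fundamental group.*

Each sufficiently large finite $n$ also gives a continuum of non-isomorphic factors. By [GS], $n_0$ must tend to infinity as $\kappa\to0$. We do not compute $n_0$, and the problem remains open for the intermediate values of $n$.

**Method.** Everything is read off from the operator $T\xi=\frac1n\sum X_i\xi X_i$, where the $X_i$ are $q$-Gaussian generators. Section 3 shows that the generators can be deformed appreciably only in a bimodule on which $\|T\|$ is at least about $|q|$. Section 4 shows that, on the bimodules deforming $\Gamma_p(K)$, this norm is at most about $|p|$. Section 5 treats the case of equality and shows that every isomorphism is nearly linear on the generators, up to unitary conjugacy. This determines the dimension. Section 6 perturbs the generators to a locally unique exact solution of a cubic equation. The $L^2$-norm of this solution determines $q$.

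Estimates for $T$ go back to [No, Sn] and are central in [BCKW, Ca]. The doubling argument in Proposition 4.2 is Popa's malleability argument [Po], applied to the deformation used by Avsec [Av]. The gauge fixing in Section 6 imitates DeTurck's trick. We do not use [OA].

## 2. Preliminaries

Throughout, $p$ and $q$ satisfy the bounds in the Theorem. Constants $C$ and $O(\cdot)$ depend only on $\kappa$ unless stated otherwise. We write $\|\cdot\|$ for operator norms and $\|\cdot\|_2$ for Hilbert norms. The integer $n$ is large, and $\epsilon=n^{-1/2}$.

### Fock space

The following standard facts [BS, BKS] apply to both parameters. The $q$-Fock space is $\mathcal F=\bigoplus_{j\ge0}\mathcal F^j$, where $\mathcal F^j=H_{\mathbb C}^{\otimes j}$ has the inner product
$$\langle h_1\otimes\dots\otimes h_j,\,k_1\otimes\dots\otimes k_j\rangle=\sum_{\sigma\in S_j}q^{\operatorname{inv}\sigma}\prod_i\langle h_i,k_{\sigma(i)}\rangle .$$
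Let $N$ be the degree operator and $\Pi_j$ the projection onto $\mathcal F^j$. The left and right creation operators satisfy, for $h,k\in H$,
$$\begin{gathered}\ell_h^*\ell_k=\langle h,k\rangle+q\ell_k\ell_h^*,\qquad r_h^*r_k=\langle h,k\rangle+qr_kr_h^*,\\ [\ell_h,r_k]=0,\qquad[\ell_h^*,r_k]=\langle h,k\rangle q^N.\end{gathered}\tag{2.1}$$
The algebra $\Gamma_q(H)$ is generated by the $X(h)=\ell_h+\ell_h^*$. The vacuum state $\tau$ is a faithful trace, and we identify $L^2(\Gamma_q(H))$ with $\mathcal F$. Elementary tensors are then polynomials in the generators, and right multiplication by $X(h)$ is $r_h+r_h^*$. Isometries of real Hilbert spaces induce embeddings, and orthogonal projections induce the trace-preserving conditional expectations.

Let $\mu:\mathcal F^j\otimes\mathcal F^k\to\mathcal F^{j+k}$ be concatenation. Its adjoint is the sum over all ways of splitting a word into two subwords, weighted by $q^{\operatorname{inv}}$. Bożejko's inequality ([Bo]; see also [No]) states that
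$$\|\mu\|^2\le\prod_{i\ge1}(1-|q|^i)^{-1}\le C.\tag{2.2}$$
In particular $\|a\|\le C\|a\|_2$ for $a\in\mathcal F^0\oplus\mathcal F^1$.

The Wick formula [EP] computes $\tau(\xi_1\cdots\xi_s)$ for elementary tensors $\xi_\alpha$ of real vectors. It is the sum of
$$q^{\operatorname{crossings}(\pi)}\prod_{\{h,k\}\in\pi}\langle h,k\rangle$$
over all pairings $\pi$ of the letters with no pair inside a single block $\xi_\alpha$. We use it in the following form.

**Block formula.** The sum over the pairings with exactly $\nu_{\alpha\beta}$ pairs between blocks $\alpha$ and $\beta$ is obtained in three steps.

1. Use the adjoint of concatenation to split each $\xi_\alpha$ into pieces of lengths $\nu_{\alpha\beta}$, in the order $\beta=\alpha-1,\dots,1,s,\dots,\alpha+1$.
2. Contract corresponding pieces by the form $(\xi,\eta)\mapsto\tau(\xi\eta)$.
3. Multiply by $q$ to the power $\sum_{\alpha<\beta<\gamma<\delta}\nu_{\alpha\gamma}\nu_{\beta\delta}$.

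Indeed, these steps count the crossings of two pairs that have, respectively, one, two, or no blocks in common.

### Tuples

For a tuple of vectors put $\|\zeta\|_2^2=\sum_i\|\zeta_i\|_2^2$. Operators act on tuples coordinatewise. If self-adjoint $n$-tuples $y$ and $z$ act on the left and right of a Hilbert space, put
$$T_{yz}\xi=\sum_iy_i\xi z_i,\qquad U_\pm\xi=(y_i\xi\pm\xi z_i)_i,\qquad V_\pm\zeta=\sum_i(y_i\zeta_i\pm\zeta_iz_i).$$
Then $T_{yz}$ is self-adjoint and $V_\pm=U_\pm^*$. Call $y$ *contractive* if $\sum y_i^2\le1$. For contractive tuples $\|T_{yz}\|\le1$. If they lie in a tracial von Neumann algebra, $T_{yz}$ also contracts the operator norm.

In such an algebra we have
$$\|T_{yz}\xi\|_2^2\le\big\|T_{yy}|\xi^*|\big\|_2\,\big\|T_{zz}|\xi|\big\|_2,\tag{2.3}$$
$$\big\|[y,|\xi^*|]\big\|_2^2+\big\|[z,|\xi|]\big\|_2^2\le2\|U_-\xi\|_2^2.\tag{2.4}$$
To see this, write $\xi=u|\xi|$ with $u$ unitary. Then
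$$\langle a\xi b^*,\xi\rangle=\big\langle|\xi|^{1/2}u^*au|\xi|^{1/2},\ |\xi|^{1/2}b|\xi|^{1/2}\big\rangle .$$
Cauchy–Schwarz gives $|\langle T_{yz}^k\xi,\xi\rangle|^2\le\langle T_{yy}^k|\xi^*|,|\xi^*|\rangle\langle T_{zz}^k|\xi|,|\xi|\rangle$. The case $k=2$ is (2.3). The case $k=1$ gives (2.4) after expanding the squares.

For contractive tuples, multiplying a row by a column also gives
$$\|(T_{yz}-T_{y'z'})a\|_2\le(\|y-y'\|_2+\|z-z'\|_2)\,\|a\|.\tag{2.5}$$

Let $M=\Gamma_q(H)$. For orthonormal $h_1,\dots,h_n\in H$, put $X_i=X(h_i)$ and $x_i=X_i/\|\sum_jX_j^2\|^{1/2}$. We call $x$ a *standard tuple*, and write $T=T_{xx}$ on any $M$-bimodule.

**Lemma 2.1.**

(a) *$\sum X_i^2=n+O(\sqrt n)$. Thus $1-C\epsilon\le\sum x_i^2\le1$.*

(b) *$\|T\|\le C\epsilon$ on the coarse bimodule $L^2(M)\otimes L^2(M)$.*

(c) *If $x'$ is the standard tuple of $h_1',\dots,h_n'$, then $T_{xx'}=\big(\frac1n\sum\langle h_i,h_i'\rangle\big)q^N+O(\epsilon)$ on $L^2(M)$.*

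(d) *The matrix $[x_jx_i-qx_ix_j]_{i,j}\in\mathbb M_n(M)$ has norm $O(\epsilon)$.*

(e) *On every $M$-bimodule, $TU_\pm=qU_\pm T+O(\epsilon)$ and $V_\pm U_\pm=2(1\pm T)+O(\epsilon)$.*

*Proof.* Write $\ell_i=\ell_{h_i}$ and $r_i=r_{h_i'}$. By (2.2), the rows $(\ell_i)$, $(r_i)$ and the columns $(\ell_i^*)$, $(r_i^*)$ have norm at most $C$. So if $\|B_i\|\le C$, then $\sum\ell_iB_i$, $\sum B_i\ell_i^*$ and their analogues for $r$ are $O(\sqrt n)$.

This proves (b). In (a) and (c), the only terms not of this form are $\sum\ell_i^*\ell_i$ and $\sum\ell_i^*r_i$, and (2.1) evaluates them.

For (d), use (2.1) to write
$$X_jX_i-qX_iX_j=\big(\ell_j\ell_i-q\ell_i\ell_j+(1-q^2)\ell_j\ell_i^*\big)+\big(\ell_j^*\ell_i^*-q\ell_i^*\ell_j^*\big)+(1-q)\delta_{ij}.$$
Each row of the first matrix and each column of the second has norm at most $C$. Hence both matrices have norm $O(\sqrt n)$.

Finally, $T(x_i\xi)-qx_iT\xi=\sum_j(x_jx_i-qx_ix_j)\xi x_j$. So (d) and its mirror image give the first part of (e). The second part follows from (a). ∎

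## 3. Local rigidity of the generators

Let $M$ be a unital subalgebra of a tracial von Neumann algebra $(\widetilde M,\tau)$. Fix $0<\gamma\le\kappa^2$, so that $q^2\le|q|-\gamma$. In this section constants may depend on $\gamma$, and we assume
$$\big\|T|_{L^2(\widetilde M)\ominus L^2(M)}\big\|\le|q|-\gamma.\tag{3.1}$$
By Lemma 2.1(c), on $L^2(\widetilde M)$ we have
$$T=\Pi_0+q\Pi_1+T_0+O(\epsilon),\qquad\|T_0\|\le|q|-\gamma,\tag{3.2}$$
where $T_0$ acts on $(\mathcal F^0\oplus\mathcal F^1)^\perp$. By duality, $\|\Pi_j\eta\|_2\le C\|\eta\|_1$ for $j=0,1$.

Call a contractive tuple $y$ *$L_0$-expanding* if
$$\|T_{yy}\eta\|_2\le(|q|-\gamma/2)\|\eta\|_2$$
for every positive $\eta\in L^2(\widetilde M)$ whose support has trace at most $L_0^{-2}$. Such an $\eta$ satisfies $\|\eta\|_1\le\|\eta\|_2/L_0$. By (3.2), $x$ is therefore $L_0$-expanding for some $L_0=L_0(\kappa,\gamma)$ and all large $n$. So is each *copy* of $x$, meaning its image under a trace-preserving automorphism of $\widetilde M$.

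**Lemma 3.1.** *Given $L_0$, there are $\delta_0,C_1>0$ with the following property. If $\epsilon\le\delta_0$, and $y,z$ are $L_0$-expanding with $\|y-x\|_2,\|z-x\|_2\le\delta_0$, then*
$$\|\zeta\|_2\le C_1\big(\|(T_{yz}-q)\zeta\|_2+\|\Pi_1\zeta\|_2\big)\qquad(\zeta\in L^2(\widetilde M)).$$

*Proof.* Put $S=T_{yz}$. Assume $\|\zeta\|_2=1$ and put $\theta=\|(S-q)\zeta\|_2$. Write $\zeta=u|\zeta|$, and let
$$\zeta_L=u(|\zeta|-L)_+,\qquad\omega(L)=\|\zeta_L\|_2 .$$
We have $\|\zeta-\zeta_L\|\le L$. If $\|a\|\le L$, then $\operatorname{Re}\langle\zeta-a,\zeta_L\rangle\ge\|\zeta_L\|_2^2$. Thus $\omega(L)$ is the distance from $\zeta$ to the operator-norm ball of radius $L$.

The supports of $\zeta_L$ have trace at most $L^{-2}$. For $L\ge L_0$, (2.3) gives $\|S\zeta_L\|_2\le(|q|-\gamma/2)\omega(L)$. Now
$$q\zeta=S(\zeta-\zeta_L)+S\zeta_L-(S-q)\zeta,$$
and the first term has operator norm at most $L$. Dividing by $q$ gives
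$$\omega(L/\kappa)\le(1-\gamma/2)\,\omega(L)+\theta/\kappa .$$
By iteration there is $L$, depending only on $\kappa,\gamma,L_0$, with $\omega(L)\le\gamma/8+2\theta/(\kappa\gamma)$.

From (3.2) and (2.5) we get
$$\gamma\|\zeta-\Pi_1\zeta\|_2-C\epsilon\le\|(T-q)\zeta\|_2\le\theta+2\delta_0L+2\omega(L).$$
For small $\delta_0$ this yields $1-\|\Pi_1\zeta\|_2\le\frac12+C\theta$, as required. ∎

**Lemma 3.2.** *Let $\delta$ and $\epsilon$ be sufficiently small. Let $y,z$ be copies of $x$ with $\|y-x\|_2,\|z-x\|_2\le\delta$ and $E_M(y_i)=E_M(z_i)$ for all $i$. Then some unitary $u\in\widetilde M$ satisfies*
$$\|yu-uz\|_2\le C(\delta^2+\sqrt\epsilon).$$

*Proof.* Form $S=T_{yz}$ and $U_-$ from $y$ and $z$. Lemma 2.1(e) applies to them. Put $s=1/(2C_1)$, and let $\xi$ be the spectral projection $1_{[1-s,1]}(S)$ applied to the vector $1$. Put $w=\xi-1$ and $\zeta=U_-\xi$. Then
$$\|w\|_2^2\le s^{-1}\langle(1-S)1,1\rangle\le C(\delta^2+\epsilon).$$
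Also
$$\|U_-(1-S)\xi\|_2^2\le2\langle(1-S)^3\xi,\xi\rangle+C\epsilon\le s^2\|\zeta\|_2^2+C\epsilon .$$
Since $SU_-=qU_-S+O(\epsilon)$, it follows that
$$\|(S-q)\zeta\|_2\le s\|\zeta\|_2+C\sqrt\epsilon.$$

Next, write
$$\zeta_i=(y_i-z_i)+(y_i-x_i)w-w(z_i-x_i)+[x_i,w].$$
The projection $\Pi_1$ kills the first term. Its $L^1$–$L^2$ bound shows that the next two terms contribute at most $C\delta\|w\|_2$ to $\|\Pi_1\zeta\|_2$. We have $\Pi_1[X_i,w]=(\ell_{h_i}^*-r_{h_i}^*)\Pi_2w$, so the last term contributes at most $C\epsilon\|w\|_2$. Therefore $\|\Pi_1\zeta\|_2\le C(\delta^2+\epsilon)$.

Applying Lemma 3.1 to each coordinate gives $\|\zeta\|_2\le C(\delta^2+\sqrt\epsilon)$.

By (3.2) and Lemma 2.1(e), $x$ and its copies satisfy $\|\eta-\tau(\eta)\|_2\le C\|[x,\eta]\|_2$. So (2.4) shows that $|\xi|$ is within $C\|\zeta\|_2$ of the scalar $\tau(|\xi|)\ge\frac12$. A unitary $u$ with $\xi=u|\xi|$ therefore satisfies $\|U_-u\|_2\le C\|\zeta\|_2$. ∎

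## 4. The bimodules of the second algebra

Let $P=\Gamma_p(K)$, with generators $Z(k)$. In this section $\mathcal F$ is its Fock space. Suppose $M\cong P^t$, and identify
$$M=e\mathcal Pe,\qquad\mathcal P=\mathbb M_d\otimes P,\qquad\operatorname{Tr}(e)=t,$$
where $\operatorname{Tr}=\operatorname{Tr}_d\otimes\tau$. No constant will depend on $d$, $t$ or $K$.

A unit vector $f$ in a Euclidean space $E$ gives an embedding $a\mapsto a^f$ of $P$ into $\Gamma_p(K\otimes E)$. Two unit vectors $f,g$ make $L^2(\Gamma_p(K\otimes E))$ a $P$-bimodule by $a\cdot\xi\cdot b=a^f\xi b^g$. Put $\rho=\langle f,g\rangle$, and let $\mathcal H_\rho$ be the subbimodule generated by $\Omega=1$. It depends only on $\rho$, because
$$\langle a\cdot\Omega\cdot b,\Omega\rangle=\tau\big((\rho^Na)\,b\big).\tag{4.1}$$
For a standard tuple $x$ of $M$, define
$$R(\rho)=\big\|T|_{\mathbb M_d\otimes\mathcal H_\rho}\big\|,\qquad\bar R(s)=\sup_{|\rho|\le s}R(\rho).$$
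Here $T$ vanishes off the corner cut out by $e$.

If $\rho=0$ or $\rho^2\dim K<1$, then $\rho^N$ is Hilbert–Schmidt. The functional (4.1) is then normal on $P\bar\otimes P^{\rm op}$, so $\mathcal H_\rho$ is contained in the coarse bimodule. By Lemma 2.1(b),
$$R(\rho)\le C\epsilon\qquad\text{if }\rho=0\text{ or }\rho^2\dim K<1.\tag{4.2}$$

**Lemma 4.1.** *The bimodule $L^2(\Gamma_p(K\otimes E))\ominus\mathcal H_\rho$ is a direct sum of copies of the $\mathcal H_{\rho p^j}$, $j\ge1$.*

*Proof.* The operators $\hat\ell_k=\ell_{k\otimes f}$ and $\hat r_k=r_{k\otimes g}$ satisfy (2.1) with parameter $p$, except that $[\hat\ell_h^*,\hat r_k]=\langle h,k\rangle\rho p^N$. Call a homogeneous vector *primitive* if all $\hat\ell_k^*$ and $\hat r_k^*$ kill it.

Let $w$ be a primitive unit vector of degree $j$. By induction on length, the vectors obtained by applying monomials in $\hat\ell,\hat r$ to $w$ span a dense subspace of the bimodule generated by $w$. Moving annihilation operators to the right shows that their inner products, and the actions of the generators on them, depend on $w$ and $\rho$ only through $\rho p^j$. Hence $w$ generates a copy of $\mathcal H_{\rho p^j}$. The same computation shows that orthogonal primitive vectors generate orthogonal bimodules.

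A homogeneous vector orthogonal to all primitive vectors lies in the closed span of the ranges of the $\hat\ell_k$ and $\hat r_k$. By induction on degree, the primitive vectors therefore generate everything. In degree zero there is only $\Omega$. ∎

### The lower bound

**Proposition 4.2.** *For each $0<\gamma\le\kappa^2$, we have $\bar R(|p|)>|q|-\gamma$ once $n$ is large in terms of $\kappa$ and $\gamma$.*

*Proof.* Let $\mathcal A=\mathbb M_d\otimes\Gamma_p(K\oplus K)$, with $\mathcal P$ in the first coordinate. Rotation by the angle $s$ and reflection in the first coordinate axis induce automorphisms $\alpha_s$ and $\beta$. They satisfy $\beta|_{\mathcal P}=\mathrm{id}$ and $\beta\alpha_s=\alpha_{-s}\beta$. Put $\widetilde M=e\mathcal Ae$, and use the trace $t^{-1}\operatorname{Tr}$ in this proof.

Suppose $\bar R(|p|)\le|q|-\gamma$. Lemma 4.1 with $\rho=1$ shows that (3.1) holds. Define
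$$D(s)=\inf\{\|v^*\alpha_s(x)v-x\|_2:\ v\in\mathcal A,\ v^*v=e,\ vv^*=\alpha_s(e)\}.$$
By continuity of $\al_s$ in $s$, $D(s)\to0$ as $s\to0$; one takes for $v$ an extension of the polar part of $\alpha_s(e)e$.

Choose a small $\delta<1$, and then $n$ large, so that the bound in Lemma 3.2 is less than $\delta$. Suppose that $v$ witnesses $D(s)<\delta$. Then $y=v^*\alpha_s(x)v$ and $z=\beta(y)$ satisfy the hypotheses of that lemma. If $u$ is the resulting unitary, the partial isometry $\alpha_s(vu\beta(v)^*)$ witnesses $D(2s)<\delta$.

Starting from $s=2^{-k}\pi/2$ with $k$ large, we obtain $D(\pi/2)<\delta$. On the other hand, Lemma 4.1 with $\rho=0$ and (4.2) give $\|T_{\alpha_{\pi/2}(x),x}\|\le C\epsilon$ on $L^2(\mathcal A)$. Hence $D(\pi/2)^2\ge2-C\epsilon$, a contradiction. ∎

For $p=0$, Proposition 4.2 contradicts (4.2). This already proves part 1 of the Corollary.

### The upper bound

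Define $J=J_{fg}$ on algebraic tensors in $\mathcal F\otimes\mathcal F$ by $J(\xi\otimes\eta)=\mu(\xi^f\otimes\eta^g)$. By the proof of Lemma 4.1, its range is dense in $\mathcal H_\rho$. The form $\tau(\xi\eta)$ identifies $\mathcal F\otimes\mathcal F$ with the Hilbert–Schmidt operators on $\mathcal F$. We write $\|\cdot\|_{\rm op}$ for their operator norm.

**Lemma 4.3.** *There is $s_0=s_0(\kappa)>0$ such that the following hold when $|\rho|\le s\le s_0$.*

(a) *$J$ extends to an isomorphism onto $\mathcal H_\rho$, and $J^*J=1+O(s)$.*

(b) *There are invertible operators $\Theta_\ell,\Theta_r=1+O(s)$ such that the left and right actions of every $a\in P$ satisfy*
$$J^{-1}aJ=\Theta_\ell^{-1}(a\otimes1)\Theta_\ell,\qquad J^{-1}a^{\rm op}J=\Theta_r^{-1}(1\otimes a^{\rm op})\Theta_r .$$

(c) *Suppose the unit vectors $f,g,f'$ have pairwise inner products of modulus at most $s$. Then, for $A_1,A_2,A_3\in\mathcal F\otimes\mathcal F$ with $A_3$ algebraic,*
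$$\big|\tau\big(J_{fg}(A_1)J_{gf'}(A_2)J_{f'f}(A_3)\big)\big|\le\|A_1\|_2\|A_3\|_2\big(\|A_2\|_{\rm op}+Cs\|A_2\|_2\big).$$

*Proof.* We first prove (c) for algebraic tensors. Apply the block formula to six blocks labelled $f,g\mid g,f'\mid f',f$, with $\nu_{12}=\nu_{34}=\nu_{56}=0$. Pairs of types $23$, $45$ and $16$ join equal labels, and these types do not occur in the exponent in step 3. Each pair of the other nine types carries a factor of modulus at most $s$.

Fix the numbers of pairs of these nine types, and sum over $\nu_{23},\nu_{45},\nu_{16}$. Each block is then split by a map
$$\mathcal F\to\mathcal F\otimes\mathcal F^{j_1}\otimes\mathcal F^{j_2}\otimes\mathcal F^{j_3},$$
up to the order of the factors. This map has norm at most $C$ by (2.2). Step 2 contracts the three resulting tensors with one another, so it is the trace of a product of three Hilbert–Schmidt operators. It is bounded by $C\prod\|A_i\|_2$.

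When all nine numbers vanish, the term is $\operatorname{Tr}(A_1A_2A_3)$. The other terms total at most $C((1-s)^{-9}-1)\prod\|A_i\|_2$. This proves (c) for algebraic tensors.

The same computation with four blocks $f,g\mid g,f$ gives
$$|\langle JA_1,JA_2\rangle-\langle A_1,A_2\rangle|\le Cs\|A_1\|_2\|A_2\|_2 .$$
This proves (a), and (c) follows in general by continuity in $A_1$ and $A_2$.

For (b), the Leibniz rule $\ell_k^*\mu=\mu(\ell_k^*\otimes1+p^N\otimes\ell_k^*)$ gives
$$\hat\ell_kJ=J(\ell_k\otimes1),\qquad\hat\ell_k^*J=J(\ell_k^*\otimes1+\rho p^N\otimes\ell_k^*).$$
Let $B_j$ be the composition
$$\mathcal F\otimes\mathcal F\xrightarrow{\,1\otimes\mu^*\,}\mathcal F\otimes\mathcal F^j\otimes\mathcal F\xrightarrow{\,\mu\otimes1\,}\mathcal F\otimes\mathcal F.$$
Then $B_0=1$, $\|B_j\|\le C$, and $B_j$ commutes with $\ell_k\otimes1$. The Leibniz rule and the identity $(\ell_k^*\otimes1)\mu^*=\mu^*\ell_k^*$ give
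$$[\ell_k^*\otimes1,B_j]=B_{j-1}(p^N\otimes\ell_k^*).$$
Put $\Theta_\ell=\sum_{j\ge0}\rho^jB_j$. Then $\Theta_\ell J^{-1}$ intertwines the left action of $Z(k)$ with $Z(k)\otimes1$. By normality it intertwines the left actions of all of $P$. The right action is symmetric. ∎

It follows from (b) that
$$J^{-1}TJ=\Theta_\ell^{-1}\Big(\sum_ix_i\,\Theta_\ell\Theta_r^{-1}\,x_i^{\rm op}\Big)\Theta_r,$$
where $x_i$ and $x_i^{\rm op}$ now act on the coarse bimodule $\mathbb M_d\otimes\mathcal F\otimes\mathcal F$. Since $x$ is contractive, replacing $\Theta_\ell\Theta_r^{-1}$ by $1$ costs $O(s)$. Thus
$$\bar R(s)\le C(\epsilon+s)\qquad(0\le s\le1),\tag{4.3}$$
the case $s>s_0$ being trivial.

We remove the constant by a tensor power argument. Given $\rho$, take in $\mathbb R^3$
$$g=(1,0,0),\qquad f=(\rho,\sqrt{1-\rho^2},0),\qquad f'=(\rho,0,\sqrt{1-\rho^2}).$$
Work in $\mathbb M_d\otimes\Gamma_p(K\otimes\mathbb R^3)$ with the trace $\operatorname{Tr}$. Identify $\mathcal P$ with $\mathcal P^g$, and let $\mathbb E$ be the expectation onto it. Let $\sigma$ be the automorphism exchanging the last two coordinates. For $a,b\in W^*(\mathcal P^f,\mathcal P^g)$ we have $\operatorname{Tr}(a\sigma(b))=\operatorname{Tr}(\mathbb E(a)\mathbb E(b))$.

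Let $\xi\in e^f\operatorname{span}(\mathcal P^f\mathcal P^g)\,e$ be a unit vector, and let $\delta>0$. Put
$$F=\mathbb E(\xi^*\xi),\qquad G=(F+\delta e)^{1/2}\in M,\qquad\Xi=\xi G^{-1}\sigma(\xi)^*.\tag{4.4}$$
Then $\|G\|_2^2=1+\delta t$ and $\|\Xi\|_2^2=\operatorname{Tr}(G^{-1}FG^{-1}F)\le1$. Regard $\Xi$ as a vector in the bimodule given by $f$ and $f'$, whose inner product is $\rho^2$. With $b_i=\mathbb E(\xi^*x_i^f\xi)$, we compute
$$\langle T\xi,\xi\rangle=\sum\operatorname{Tr}(b_ix_i),\quad\ \langle T\Xi,\Xi\rangle=\sum\|G^{-1/2}b_iG^{-1/2}\|_2^2,\quad\ \langle TG,G\rangle=\sum\|G^{1/2}x_iG^{1/2}\|_2^2 .$$
Cauchy–Schwarz gives
$$\langle T\xi,\xi\rangle^2\le\langle T\Xi,\Xi\rangle\,\langle TG,G\rangle.\tag{4.5}$$

Letting $\delta\to0$ and using Lemma 4.1, we get
$$\bar R(s)^2\le\bar R(s^2).\tag{4.6}$$
Together with (4.3), this gives $\bar R(s)\le C^{2^{-k}}(\epsilon^{2^{-k}}+s)$ for every $k$. Hence, uniformly in $s\in[0,1]$,
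$$\bar R(s)\le s+o(1)\qquad(n\to\infty).\tag{4.7}$$

## 5. Isomorphisms are nearly linear

Consider a sequence of isomorphisms $\Gamma_q(H)\cong\Gamma_p(K)^t$ with $\dim H\to\infty$. Infinite dimensions are allowed. All the data except $\kappa$ may vary along the sequence, and we suppress the index.

**Proposition 5.1.** *We have $p-q\to0$ and $t\to1$, and eventually $\dim K=\dim H$. After exchanging the two algebras whenever $t>1$, we can identify $H$ with $K$, and $M$ with a corner $ePe$, so that*
$$\sup_{\|h\|_2=1}\|X(h)-Z(h)\|_2\to0.\tag{5.1}$$

*Proof.* Choose standard tuples $x$ of $M$ of size $n\to\infty$.

*Step 1: the moduli of the parameters.* Proposition 4.2 and (4.7) give
$$|q|-o(1)\le\bar R(|p|)\le|p|+o(1).$$
By (4.6), $\bar R(|p|^{2^k})\ge|q|^{2^k}-o(1)$ for each fixed $k$. If $\dim K$ were bounded along a subsequence, this would contradict (4.2) for large $k$. So $\dim K\to\infty$.

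After halving $\kappa$, the hypotheses are therefore symmetric in the two algebras. Hence $|p|-|q|\to0$. By this symmetry we may also assume $t\le1$ and $d=1$.

*Step 2: the case of equality.* Fix $k$ so large that $s=|p|^{2^k}$ is always at most $s_0$. Note that $s$ is bounded away from zero along the sequence. The constants below do not depend on $k$.

By Step 1 and (4.7), there is $\rho$ with $|\rho|\le s$ and $R(\rho)=s+o(1)$. Choose $\xi$ as in (4.4) with $|\langle T\xi,\xi\rangle|=s+o(1)$, and let $\delta\to0$ along the sequence. Let $Q$ be the projection onto $\mathcal H_{\rho^2}=\overline{\operatorname{span}}\,P^fP^{f'}$. Lemma 4.1 and (4.7) give
$$\langle T\Xi,\Xi\rangle\le s^2\big(\|Q\Xi\|_2^2+|p|\,\|\Xi-Q\Xi\|_2^2\big)+o(1).$$
Since $\langle TG,G\rangle\le1+o(1)$, inequality (4.5) forces
$$\|Q\Xi\|_2\to1,\qquad\langle TG,G\rangle\to1.$$

By Lemma 2.1(c), the second limit gives $\|G-t^{-1/2}e\|_2\to0$, and so $\|F-e/t\|_1\to0$. The antiunitary $a\cdot\Omega\cdot b\mapsto b^*\cdot\Omega\cdot a^*$ commutes with $T$, so the same argument applies on the other side of $\xi$. Thus, uniformly for $a$ in the unit ball of $P$,
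$$\langle a\cdot\xi,\xi\rangle=\tau(ea)/t+o(1),\qquad\langle\xi\cdot a,\xi\rangle=\tau(ea)/t+o(1).\tag{5.2}$$

Write $\xi=J_{fg}(A)$. Then $\sigma(\xi)^*=J_{gf'}(A^*)$ and $\|\xi G^{-1}\|_2^2\le t$. Lemma 4.3(a),(c) give
$$\|Q\Xi\|_2\le\sqrt t\,(\|A\|_{\rm op}+Cs).$$
But $t\le1$ and $\|A\|_2\le1+Cs$. So eventually
$$t\ge1-Cs,\qquad\|A\|_{\rm op}\ge1-Cs.$$
Consequently $\|A-\eta_1\otimes\eta_2\|_2\le Cs^{1/2}$ for some unit vectors $\eta_1,\eta_2\in L^2(P)$.

By (5.2) and Lemma 4.3(a),(b), both $\eta_1\eta_1^*$ and $\eta_2^*\eta_2$ are within $Cs^{1/2}$ of $1$ in $L^1$. Polar decomposition and the inequality $(\sqrt\lambda-1)^2\le|\lambda-1|$ give unitaries $u_j\in P$ with $\|\eta_j-u_j\|_2\le Cs^{1/4}$. Using Lemma 4.3(b) again,
$$\|\xi-u_1\cdot\Omega\cdot u_2\|_2\le Cs^{1/4}.$$

Now $\|T\|=s+o(1)$ on $\mathcal H_\rho$, and $\tau(x_i)=0$. By (4.1), eventually
$$s(1-Cs^{1/4})\le\Big|\sum_i\tau\big(\rho^N(u_1^*x_iu_1)\,u_2x_iu_2^*\big)\Big|\le s\,\|\Pi_1(u_1^*xu_1)\|_2+s^2 .$$
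Here and for the rest of the proof, $\Pi_1$ refers to $P$. Since $k$ was arbitrary, $t\to1$. After conjugating $M$ by suitable unitaries of $P$, we also have $\|\Pi_1x\|_2\to1$.

*Step 3: the dimension.* Define a contraction $W:H\to K$ by $Z(Wh)=\Pi_1X(h)$. Its restriction to the span of $h_1,\dots,h_n$ has squared Hilbert–Schmidt norm $n-o(n)$. Take the $\lfloor n/2\rfloor$ largest singular values of this restriction. They tend to $1$ uniformly, so the singular vectors give orthonormal families $h_i'\in H$ and $k_i\in K$ with
$$\max_i\|X(h_i')-Z(k_i)\|_2\to0.$$

Let $\Phi_P=p^N$ on $L^2(P)$. Let $\Phi_M$ be the operator $q^N$ of $L^2(M)$, extended by zero to $L^2(P)$. Applying Lemma 2.1(c) and (2.5) to the standard tuples of these two families gives
$$\sup_{a\in P,\ \|a\|\le1}\|(\Phi_M-\Phi_P)a\|_2\to0.\tag{5.3}$$
Taking $a=Z(k_1)$ yields $p-q\to0$.

The eigenvalue $q$ of $\Phi_M$ and the eigenvalue $p$ of $\Phi_P$ are uniformly isolated. Their eigenspaces are the respective spaces of degree one. Taking $a=X(h)$ in (5.3) therefore shows that $\|X(h)-Z(Wh)\|_2\to0$, uniformly over all unit vectors $h\in H$. In particular $\|W^*W-1\|\to0$.

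Taking $a=Z(k)$ shows that $Z(k)$ is within $o(1)$ of the span of $X(H)$, uniformly over unit vectors $k\in K$. So eventually no such $k$ is orthogonal to $WH$, and $W$ is invertible. Identifying $H$ with $K$ by the polar part of $W$ gives (5.1). ∎

## 6. Recovering the parameter exactly

Fix a sign $c=\pm1$, and let $I=\{q:\kappa\le cq\le1-\kappa\}$. For $q\in I$ consider the equation $\mathcal E(y)=0$, where
$$\mathcal E(y)_i=\sum_j\big(c\,y_j^2y_i+c\,y_iy_j^2-2y_jy_iy_j\big)-2(c-q)y_i .$$
For tuples $y,z$ acting on the left and right, define $\mathcal L\zeta$ by making the substitutions
$$y_iy_jy_k\mapsto\zeta_iz_jz_k+y_i\zeta_jz_k+y_iy_j\zeta_k,\qquad y_i\mapsto\zeta_i$$
in the cubic and linear terms of $\mathcal E$. When $y=z$, this is the derivative of $\mathcal E$. In general, telescoping gives
$$\mathcal LU_-\xi=\mathcal E(y)\xi-\xi\mathcal E(z).\tag{6.1}$$

Suppose $\sum y_i^2$ and $\sum z_i^2$ are within $\delta$ of $1$, and both tuples satisfy Lemma 2.1(d) with error $\delta$. Put $S=T_{yz}$. The terms $\sum_j(y_jy_i\zeta_j+\zeta_jz_iz_j)$ then equal $\frac q2(U_+V_++U_-V_-)\zeta$ up to $O(\delta)$. Collecting the remaining terms gives
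$$\mathcal L=2(q-S)+(c-q)U_+V_+-qU_-V_-+O(\delta).\tag{6.2}$$
As in Lemma 2.1(e),
$$\big(2(q-S)+(c-q)U_+V_+\big)U_+=U_+B(S)+O(\delta),\tag{6.3}$$
where $B(s)=2q(1-s)+2(c-q)(1+s)$. Since $q$ and $c-q$ have the same sign, $|B|\ge4\kappa$ on $[-1,1]$.

### Existence of a solution

**Proposition 6.1.** *For $n$ large in terms of $\kappa$, and each $q\in I$, there is a self-adjoint tuple $y=y^q$ in $\Gamma_q(\mathbb R^n)$ with the following properties.*

(a) *$\mathcal E(y)=0$.*

(b) *For each unit vector $v\in\mathbb R^n$, $\ \|\sqrt n\sum v_iy_i-X(v)\|\le C\epsilon$.*

(c) *For each traceless matrix $A$, the element $\sum A_{ij}y_iy_j$ has trace zero and norm at most $Cn^{-1}\|A\|_{\rm HS}$.*

(d) *The function $\phi(q)=\tau\big(\sum_i(y_i^q)^2\big)/(c-q)$ is strictly increasing on $I$.*

*Proof.* We construct $y^q$ holomorphically in $q$. Fix a complex neighbourhood of $I$, depending only on $\kappa$, on which $\kappa/2\le|q|\le1-\kappa/2$ and $|B(q^k)|\ge2\kappa$ for all $k\ge0$.

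*A Banach algebra.* Let $|\cdot|$ be the Euclidean norm on $(\mathbb C^n)^{\otimes k}$. Let $\mathcal B$ consist of the series $a=\sum_ka_k$, $a_k\in(\mathbb C^n)^{\otimes k}$, with
$$\|a\|_{\mathcal B}=\sum_k(4/\kappa)^k|a_k|<\infty .$$
By the block formula for three blocks, the product of tensors $\xi,\eta$ in $\Gamma_q(\mathbb R^n)$ is a sum over $j$. Its $j$th term uses $\mu^*$ to split $j$ letters off the right of $\xi$ and the left of $\eta$, contracts these pieces, and concatenates the remainder.

This formula is polynomial in $q$, so it defines an associative product for complex $q$ as well. In Euclidean norm, each splitting is bounded by its sum of weights $|q|^{\operatorname{inv}}$, which is at most $C$. The contraction contributes at most $\sum_{\sigma\in S_j}|q|^{\operatorname{inv}\sigma}\le(2/\kappa)^j$, and it lowers the degree by $2j$. Hence $\|ab\|_{\mathcal B}\le C\|a\|_{\mathcal B}\|b\|_{\mathcal B}$, and the product is holomorphic in $q$.

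For real $q$, the formula $\|a\|^2=\lim_k\tau((a^*a)^k)^{1/k}$ gives $\|a\|\le C\|a\|_{\mathcal B}$ on polynomials. So $\mathcal B$ maps by a bounded $*$-homomorphism into $\Gamma_q(\mathbb R^n)$.

Let $\mathcal T$ be the space of tuples $y\in\mathcal B^n$ for which $v\mapsto\sum v_iy_i$ is $O(n)$-equivariant. Give it the norm
$$\|y\|_{\mathcal T}=\Big(\sum_i\|y_i\|_{\mathcal B}^2\Big)^{1/2}=\sum_k(4/\kappa)^k\Big(\sum_i|(y_i)_k|^2\Big)^{1/2}.$$
The two expressions agree by equivariance. Both equal $\sqrt n\,\|\sum v_iy_i\|_{\mathcal B}$ for every real unit vector $v$.

In this proof put $x_i=X_i/\sqrt n$. The formulas for the annihilation operators, and the relations (2.1), extend polynomially to complex $q$. In Euclidean norm, the creation rows and annihilation columns still have norm at most $C$. Only these facts were used in the estimates of Lemma 2.1. Thus those estimates, and (6.2)–(6.3), hold for $x$ in Euclidean norm with error $O(\epsilon)$. The operators involved change the degree by a bounded amount, so the estimates also hold in $\mathcal B$ and $\mathcal T$.

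*Solving the equation.* Define
$$\mathcal G(y)_i=\mathcal E(y)_i+q[y_i,w(y)],\qquad w(y)=\sum_j[x_j,y_j].$$
By Cauchy–Schwarz, $\mathcal G$ is a cubic polynomial map of $\mathcal T$ whose coefficients have norm at most $C$. We have $\mathcal G(x)=O(\epsilon)$. The added term has derivative $qU_-V_-$ at $x$, so
$$\mathcal G'(x)=2(q-q^N)+(c-q)U_+V_++O(\epsilon).$$

By equivariance, each $\zeta\in\mathcal T$ has the form $\lambda x+\zeta'$, where $\zeta'$ has no component of degree one. Put
$$\eta=\tfrac12(q-q^N)^{-1}\zeta',\qquad\mathcal I\zeta=\eta+U_+B(q^N)^{-1}\big(\tfrac\lambda2-(c-q)V_+\eta\big).$$
Then $\|\mathcal I\|\le C$, and (6.3) gives $\mathcal G'(x)\mathcal I=1+O(\epsilon)$. So $\zeta\mapsto\zeta-\mathcal G(x+\mathcal I\zeta)$ is a strict contraction of a ball of radius $C\epsilon$ about zero.

Iterating from zero produces $y=x+O(\epsilon)$ in $\mathcal T$, holomorphic in $q$, with $\mathcal G(y)=0$. For real $q$ the iteration preserves self-adjointness.

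Every tuple satisfies the polynomial identity $\sum_i[y_i,\mathcal E(y)_i]=0$. Hence $\sum_i[y_i,[y_i,w(y)]]=0$. For real $q$, pairing this with $w(y)$ in $L^2$ shows that all $[y_i,w(y)]$ vanish. This proves (a). The estimate $\|y-x\|_{\mathcal T}\le C\epsilon$ proves (b).

For (c), equivariance makes the matrix $[\tau(y_iy_j)]$ scalar, which gives the assertion about the trace. For traceless $A$, the element $\sum A_{ij}x_ix_j$ is the tensor $A/n$ of degree two, so its norm is at most $C\|A\|_{\rm HS}/n$. By (b) and singular value decomposition, replacing $x$ by $y$ costs at most $C\epsilon\operatorname{Tr}|A|/n\le C\|A\|_{\rm HS}/n$.

Finally, interpret $\tau$ as the component of degree zero. Then $\phi(q)=(c-q)^{-1}+O(\epsilon)$ is holomorphic on our fixed neighbourhood. Cauchy's estimate gives $\phi'(q)=(c-q)^{-2}+O(\epsilon)>0$ on $I$, proving (d). ∎

### Uniqueness of the solution

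**Proposition 6.2.** *In Proposition 5.1, if all the spaces $H$ are finite-dimensional, then eventually $p=q$.*

*Proof.* We may pass to subsequences and decrease $\kappa$. So assume that $p,q\in I$, that $H=K=\mathbb R^n$, that $M=ePe$, and that (5.1) holds. Put
$$y=y^q\in M^n,\qquad z=\Big(\frac{c-q}{c-p}\Big)^{1/2}y^p\in P^n.$$
Both tuples solve $\mathcal E=0$ with parameter $q$. So does $Oz=(\sum_jO_{ij}z_j)_i$ for every orthogonal matrix $O$.

By Proposition 6.1(b), each of these tuples is within $o(1)$ of a standard tuple of its own algebra in the norm $(\sum_i\|\cdot\|^2)^{1/2}$. Hence the estimates of Lemma 2.1, and (6.2)–(6.3), hold for them with error $o(1)$. Also $\|y-z\|_2\to0$. Therefore
$$\Delta=\inf\{\|y\xi-\xi(Oz)\|_2:\ O\text{ orthogonal},\ \xi\in eL^2(P),\ \|\xi\|_2=1\}\to0.$$

The operator $\sum_i[z_i,[z_i,\cdot]]$ kills $1$ and equals $2(1-p^N)+o(1)$, so it has a uniform spectral gap. The same holds for $y$ on $L^2(M)$. For any $O$ and $\xi$ as above, put $\zeta=y\xi-\xi(Oz)$. Then (2.4) gives
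$$\big\||\xi|-1\big\|_2+\|\xi^*\xi-1\|_1+\|\xi\xi^*-e/t\|_1\le C\|\zeta\|_2.\tag{6.4}$$

If $\Delta=0$, compare $\|y\xi\|_2$ with $\|\xi z\|_2$ along a minimizing sequence. By (6.4), $t^{-1}\tau(\sum y_i^2)=\tau(\sum z_i^2)$. This says that $\phi(q)=\phi(p)$, so $p=q$. It remains to rule out $\Delta>0$ along a subsequence.

*Choice of a near-minimizer.* Choose $O$ and $\xi$ with $\|\zeta\|_2^2\le\Delta^2+\Delta^4$. Then replace $O$ by a minimizer for this fixed $\xi$. Put $z'=Oz$, and form $S$, $U_\pm$, $V_\pm$ on $eL^2(P)$ from $y$ and $z'$. Since $V_-U_-\ge\Delta^2$ and $\xi$ nearly attains this bound,
$$\|V_-\zeta\|_2\le C\Delta^2=o(\|\zeta\|_2).\tag{6.5}$$
The choice of $O$ maximizes the trace of the real matrix $m_{ij}=\langle y_i\xi,\xi z_j'\rangle$. Hence $m$ is symmetric and positive semidefinite.

By (6.4), $\xi$ is within $o(1)$ of a unitary $u\in P$. By (2.5), $\langle T_{zz'}u,u\rangle\to1$. Lemma 2.1(c) gives $|\langle p^Nu,u\rangle|\to1$. After multiplying $\xi$ by a phase, we may therefore assume $\|\xi-1\|_2\to0$.

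Now (5.1) and Proposition 6.1(b) give $\|nm-O^{\mathsf T}\|\to0$. An orthogonal matrix close to a positive matrix is close to the identity, so $\|O-1\|\to0$. Consequently
$$\sup_{\|v\|_2=1}\Big\|\frac{\sqrt n}2\sum_jv_j(U_+\xi)_j-Z(v)\Big\|_2\to0.\tag{6.6}$$

*The linearized equation.* By (6.1), $\mathcal L\zeta=0$. Thus (6.2) and (6.5) give
$$\big\|2(q-S)\zeta+(c-q)U_+V_+\zeta\big\|_2=o(\|\zeta\|_2).$$
Apply $V_+$ and use the adjoint of (6.3). Since $B(S)$ has a uniformly bounded inverse, we obtain
$$\|V_+\zeta\|_2=o(\|\zeta\|_2),\qquad\text{and hence}\qquad\|(S-p)\zeta\|_2=o(\|\zeta\|_2).\tag{6.7}$$

*The component of degree one.* Put $b_{ij}=\langle\zeta_i,(U_+\xi)_j\rangle$, and let $\Pi_1$ refer to $P$. By (6.6),
$$2\|\Pi_1\zeta\|_2\le\sqrt n\,\|b\|_{\rm HS}+o(\|\zeta\|_2).$$
Because $m$ is symmetric,
$$b_{ij}=\tau(\xi\xi^*y_jy_i)-\tau(\xi^*\xi\,z_i'z_j').$$
By Proposition 6.1(c) and (6.4), the traceless part of $b$ has Hilbert–Schmidt norm at most $C\|\zeta\|_2/n$. Its scalar part has Hilbert–Schmidt norm $n^{-1/2}|\operatorname{Tr}b|$, and $\operatorname{Tr}b=\langle V_+\zeta,\xi\rangle=o(\|\zeta\|_2)$. Therefore
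$$\|\Pi_1\zeta\|_2=o(\|\zeta\|_2).\tag{6.8}$$

*Conclusion.* Apply Lemma 3.1 to the trivial inclusion $P\subset P$, with parameter $p$ and $\gamma=\kappa^2$. After multiplication by $1-o(1)$, the tuples $y$ and $z'$ are contractive. They are within $o(1)$ in $\|\cdot\|_2$ of the standard tuple of $P$. Moreover $T_{yy}=\Phi_M+o(1)$ and $T_{z'z'}=\Phi_P+o(1)$. Since $t\to1$ and $p-q\to0$, the argument preceding Lemma 3.1 shows that both tuples are $L_0$-expanding for a fixed $L_0$.

The lemma, (6.7) and (6.8) now give $\|\zeta\|_2=o(\|\zeta\|_2)$. This contradicts $\|\zeta\|_2\ge\Delta>0$. ∎

## 7. Proof of the Theorem

If $\dim H=\infty$, apply Proposition 5.1 to a constant sequence. It gives $p=q$, $t=1$ and $\dim K=\infty$.

In finite dimensions, Propositions 5.1 and 6.2 apply to every sequence of isomorphisms with $\dim H\to\infty$. So there is $n_0=n_0(\kappa)$ such that every isomorphism $\Gamma_q(H)\cong\Gamma_p(K)^t$ with $\dim H\ge n_0$ satisfies
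$$\dim K=\dim H,\qquad p=q,\qquad\tfrac12<t<2 .$$
Thus $t$ belongs to the fundamental group of $\Gamma_q(H)$. The same conclusion shows that this whole group lies in $(\frac12,2)$. It is therefore trivial, and $t=1$. The converse is immediate. ∎
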